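\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\W}{\mathcal W}
\newcommand{\C}{\mathcal C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\wM}{\widehat M}
\DeclareMathOperator{\Tw}{Tw}
\DeclareMathOperator{\Perf}{Perf}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\Sh}{Sh}
\DeclareMathOperator{\ms}{SS}

\begin{document}

\title{Weinstein subdomains and null-homotopic twisted complexes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For any stably polarized Weinstein domain $X$, we determine the localizations of its wrapped Fukaya category that come from Weinstein subdomains of the stabilizations $X\times T^*D^k$. Up to stabilization, this solves a classification problem of Lazarev and Sylvan. The main step identifies the twisted complexes that are isomorphic to Lagrangian disks. They are the chain complexes of finite simplicial pairs that map null-homotopically to $X$.

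When $X$ is contractible and small primes are inverted, every finite localization occurs, with $k$ linear in $\dim X$. Over $\Z$, Steenrod operations obstruct this. We also obtain classifications without stabilization, including one for the cotangent bundle of every closed manifold of dimension at least five.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Main results}

A basic question about a wrapped Fukaya category is which of its localizations come from geometry. Let $X_0\subset X$ be a \emph{Weinstein subdomain}, that is, a sublevel set after a Weinstein homotopy. Viterbo restriction exhibits $\Tw\W(X_0)$ as the quotient of $\Tw\W(X)$ by the cocores of the critical handles outside $X_0$ \cite{GPS1}. We call the thick subcategory of $\Perf\W(X)$ generated by these cocores the \emph{kernel} of the subdomain.

Lazarev and Sylvan \cite{LS}, using disks of Abouzaid and Seidel \cite{AS}, constructed subdomains that invert any finite set of primes when $\dim X\ge10$. They proved that nothing else occurs in the cotangent bundle of a closed, simply connected, spin manifold, and recorded Abouzaid's extension to finite fundamental groups. They then asked for the classification in an arbitrary Weinstein domain, as a counterpart to the thick subcategory theorems of Hopkins--Neeman \cite{Nee} and Thomason \cite{Tho}. With Tanaka \cite{LST}, they later replaced primes by arbitrary finite CW complexes. These constructions perform the same operation on every cocore, and we know of no classification in high dimensions beyond the cotangent bundles just mentioned. We solve the problem up to stabilization.

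Throughout, $X$ is a connected Weinstein domain of dimension $2d$, or more generally a Weinstein pair. For a pair, the handles outside a subdomain are attached away from the stop, as in \cite{LS,LST}. We assume that $X$ is \emph{stably polarized}: $TX$ is stably the complexification of a real bundle. The polarization supplies gradings and orientations, and coefficients lie in a principal ideal domain $R$. Put
\[X_k=X\times T^*D^k.\]
Multiplication by a cotangent fiber identifies $\Tw\W(X)$ with $\Tw\W(X_k)$ \cite{GPS1}. We call a thick subcategory of $\Perf\W(X;R)$ \emph{geometric} if it is the kernel of a Weinstein subdomain of some $X_k$.

To state the answer we need a presentation of $\W(X)$. It follows from \cite{GPS2} (see Section \ref{sec:models}) that there are a finite simplicial complex $S$, homotopy equivalent to $X$, and a localization functor
\begin{equation}\label{eq:pres}
\Tw R[S]\longrightarrow\Tw\W(X;R)^{\mathrm{op}}.
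\end{equation}
Here $R[S]$ has an object $P_\sigma$ for each simplex and a generating morphism $P_\tau\to P_\sigma$ whenever $\sigma\le\tau$, meaning that $\sigma$ is a face of $\tau$. Passing to the opposite category changes neither the objects nor the thick subcategories.

A \emph{labelled pair} is a finite simplicial pair $(K,K')$ with an order-preserving map $g$ from the simplices of $K$ to those of $S$. It defines a twisted complex
\[C(K,K')=\bigoplus_{\kappa\in K\setminus K'}P_{g(\kappa)}[\dim\kappa],\]
whose differential is the simplicial boundary. It also defines, by barycentric subdivision, a continuous map $K\to S\simeq X$. We call the pair \emph{null-homotopic} if this map is.

\begin{theorem}\label{thm:main}
A thick subcategory of $\Perf\W(X;R)$ is geometric if and only if it is generated by $C(K,K')$ for a null-homotopic labelled pair. In that case, for every $k\ge2d+2\dim K+3$, it is the kernel of a Weinstein subdomain of $X_k$ whose complement is a single handle.
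\end{theorem}

So there are exactly two constraints. The generator must be the chain complex of a space, and that space must contract in $X$. The prime localizations of \cite{LS} arise from unions of Moore spaces with constant labels. The theorem holds for every presentation constructed in Section \ref{sec:models}, so its criterion does not depend on the choice.

Our second result says that the first constraint disappears once small primes are inverted. It also bounds the number of stabilizations in terms of $d$ alone.

\begin{theorem}\label{thm:uniform}
Let $R\subset\Q$ be a subring containing $1/(2d+4)!$, and let $k\ge15d+30$.
\begin{enumerate}
\item Every object of $\Tw\W(X;R)$ is isomorphic to an embedded, possibly disconnected, exact Lagrangian brane in $X_k$.
\item Suppose that $X$ is aspherical, and let $\widetilde S$ be the universal cover of $S$. The objects isomorphic to Lagrangian disks in $X_k$ are exactly those coming from $\Tw R[\widetilde S]$. The geometric subcategories are exactly those generated by one such object, and each is the kernel of a Weinstein subdomain of $X_k$.
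\end{enumerate}
In particular, if $X$ is contractible, then every twisted complex is a disk in $X_k$, and every finitely generated thick subcategory is the kernel of a subdomain of $X_k$.
\end{theorem}

No bounding cochains or local systems are used in (1). It says that $\W(X_k;R)$ already contains all mapping cones. For $X$ a point this is known in a sharper form, over $\Z$ and for $k\ge5$ \cite{LS}. The corresponding question for surfaces is studied in \cite{HKK,AuS}. The idea that stabilization should make cones geometric goes back to Nadler and Tanaka \cite{NT}, whose morphisms are Lagrangian cobordisms.

Small primes really do behave differently.

\begin{theorem}\label{thm:steenrod}
There are a contractible Weinstein pair $X$ and an object of $\Tw\W(X;\Z)$ that generates a non-geometric thick subcategory.
\end{theorem}

Finally, we obtain classifications inside fixed Weinstein domains, with no stops and no further stabilization.

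\begin{theorem}\label{thm:product}
Let $X$ be a stably polarized Weinstein domain and $N$ a closed connected manifold. The kernel of any Weinstein subdomain $V\subset X\times T^*N$ is generated by $E\times T^*_qN$, where $E=C(K,K')$ for a null-homotopic labelled pair. Hence
\[\Perf\W(V;R)\cong\Perf\big(\W(X;R)/E\big)\otimes\Perf C_*(\Omega N;R).\]
Each such $E$ occurs if $\dim N\ge2d+2\dim K+3$. If $X$ is aspherical, $R$ is as in Theorem \ref{thm:uniform}, and $\dim N\ge15d+30$, then all of them occur in the same domain $X\times T^*N$.
\end{theorem}

\begin{corollary}\label{cor:cotangent}
Let $N$ be any closed connected manifold. Every Lagrangian disk in $T^*N$ is isomorphic to $C\otimes T^*_qN$ for a finite complex $C$ of free abelian groups. Every Weinstein subdomain of $T^*N$ has category $\Tw\W(T^*N;\Z)[1/P]$, where $P$ is a finite set of primes, possibly empty or containing $0$. If $\dim N\ge5$, every $P$ occurs.
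\end{corollary}

The last sentence is due to \cite{LS}. The rest removes the hypotheses on the fundamental group and on spin structures there, and confirms the expectation expressed there for infinite fundamental groups.

\begin{remark}
The kernel of a subdomain of $X$ itself is generated by disks, so it satisfies the criterion of Theorem \ref{thm:main}. The converse can fail without stabilization, as it does for $T^*S^1$ \cite{LS}. We do not determine the least possible $k$, and we do not treat domains without a stable polarization.
\end{remark}

\subsection{Outline of proofs}

Kernels are generated by Lagrangian disks, so the problem is to decide which twisted complexes are disks. By a disk we mean an exact Lagrangian $D^n$ with Legendrian boundary. A disk is \emph{trivial} if, once the stop is forgotten, it is isotopic to the standard filling of a small Legendrian unknot. A trivial disk can still link the stop in a complicated way.

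\begin{theorem}\label{thm:disks}
For an object $E$ of $\Tw\W(X;R)$, the following are equivalent.
\begin{enumerate}
\item $E$ is isomorphic to a Lagrangian disk in some $X_k$.
\item $E$ is isomorphic to a trivial disk in some $X_k$.
\item $E$ is isomorphic to a shift of $C(K,K')$ for a null-homotopic labelled pair.
\end{enumerate}
Given (3), any $k\ge2d+2\dim K+3$ works in (2).
\end{theorem}

We prove (3)$\Rightarrow$(2) in Section \ref{sec:proofs}. After stabilization, $X$ becomes a cotangent bundle with a stop. The null-homotopy places $K$ inside a ball in the base. Over that ball we stretch the front of an unknot, so that its two sheets pass through the stop along neighborhoods of $K$ and $K'$.

We prove (1)$\Rightarrow$(3) in Section \ref{sec:classify}. One stabilization makes any disk trivial, a variant of an observation of Courte and Ekholm \cite{CoE}. We follow the resulting contact isotopy by the method of broken geodesics \cite{Cha}, in the sheaf-theoretic form of \cite{GKS}. This expresses the disk through a subset of a contractible space of broken geodesics.

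For Theorem \ref{thm:uniform}, the difficulty is that a twisted complex can occupy arbitrarily many degrees. We fold it into two degrees by applying Reidemeister moves to the stop of $T^*D^2$.

\begin{proof}[Proof of Theorem \ref{thm:main}]
By Theorem \ref{thm:disks}, each cocore outside a subdomain is a shift of the complex of a null-homotopic pair. The disjoint union of these pairs is null-homotopic, and its complex generates the kernel. Conversely, a null-homotopic pair gives a trivial disk in $X_k$. By Lemma \ref{lem:carve}, this disk is the cocore of a handle whose complement is a Weinstein subdomain.
\end{proof}

\section{Proof of results}\label{sec:proofs}

\subsection{Sheaf models}\label{sec:models}

Sheaves are complexes of sheaves of $R$-modules. We write $\ms$ for microsupport and $\ms^\infty$ for its part at infinity \cite{KS}. We use the following results.

\begin{itemize}
\item[(A)] \cite{GPS1} Removing part of a mostly Legendrian stop is the quotient by its linking disks. Products of Lagrangians define a fully faithful K\"unneth functor, compatible with stop removal. The product of a cotangent fiber and a linking disk is a linking disk. A positive isotopy whose boundary converges into the stop is a cofinal wrapping.

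\item[(B)] \cite[Theorem 1.1, Proposition 1.3]{GPS2} For an analytic manifold $M$ and a closed subanalytic isotropic $\Lambda\subset S^*M$, the category $\Perf\W(T^*M,\Lambda)^{\mathrm{op}}$ is the category of compact objects in $\Sh_\Lambda(M)$. Linking disks corepresent microstalks, and fibers off the front corepresent stalks. Stop removal and open inclusions correspond to the left adjoints of inclusion and restriction of sheaves.

\item[(C)] \cite[Theorem 3.7, Proposition 3.12]{GKS} A contact isotopy of $S^*M$ induces an autoequivalence of $\Sh(M)$ that moves $\ms^\infty$ accordingly. A family of sheaves microsupported along the movie of the isotopy is determined by its initial value. In particular, the autoequivalence fixes sheaves whose $\ms^\infty$ avoids the support of the isotopy.

\item[(D)] \cite[Theorem 1.2]{KL} For closed conic subanalytic isotropics $c\subset T^*M$ and $c'\subset T^*N$, exterior product gives $\Sh_c(M)\otimes\Sh_{c'}(N)\cong\Sh_{c\times c'}(M\times N)$.
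\end{itemize}

A \emph{model} $(M,\Lambda)$ consists of three things: a closed analytic manifold $\wM$; a compact connected subanalytic domain $M\subset\wM$, possibly with corners, that is a retract of $\wM$; and a closed subanalytic isotropic $\Lambda\subset S^*\wM$ lying over $M$. Let $M^+$ be $M$ with an exterior collar. Let $Y(M,\Lambda)$ be the convexification of the sector $T^*M^+$, stopped at $\Lambda$. We choose its Liouville form to be standard over $M$ and to have core $M$. The relative core is then $c_\Lambda=M\cup\mathbb R_{>0}\Lambda$. Products of models are models, with relative core the product of the relative cores.

Put $\C(M,\Lambda)=\Sh_{c_\Lambda}(\wM)$. Convexification removes the boundary stop of $T^*M^+$, whose linking disks are fibers over the collar. So (A) and (B) give
\[\Perf\W(Y(M,\Lambda))^{\mathrm{op}}\cong\C(M,\Lambda)^c.\]
We write $h_E:\C(M,\Lambda)\to\Mod R$ for the functor corepresented by an object $E$. It determines $E$. If $L$ is a Lagrangian over $M^+$, then $h_L$ can be computed by regarding $L$ as a Lagrangian in $T^*\wM$.

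Choose a subanalytic Whitney triangulation of $\wM$ whose conormals contain $\Lambda$ and in which $M$ is a subcomplex $S$. Let $\Lambda_S$ be the union of the conormals to the simplices of $S$. Then $\C(M,\Lambda_S)$ is the category of functors from the face poset of $S$ to $\Mod R$. Its compact objects form $\Tw R[S]$, with $P_\sigma$ corepresenting the stalk on $\sigma$ \cite{GPS2}. Stop removal from $\Lambda_S$ to $\Lambda$, together with the next lemma, gives \eqref{eq:pres}.

\begin{lemma}\label{lem:present}
The pair $X_{2d+1}$ is deformation equivalent, compatibly with polarizations, to $Y(M,\Lambda)$ for a model with $M\simeq X$ and $\dim M=3d+1$.
\end{lemma}

\begin{proof}
The case $d=0$ is clear, so let $d\ge1$. Let $\xi\otimes\mathbb C\cong TX$ be the stable polarization. Since $X$ has homotopy dimension at most $d$, there is a real bundle $\nu$ of rank $d+1$ with $TX\oplus\nu$ stably isomorphic to $\xi$. Let $M$ be the disk bundle of $\nu$.

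The disk cotangent bundle of $M$ is a disk bundle over $X$ of rank $4d+2$. Its stable class is $\nu+\xi=2\xi-TX=0$, so it is trivial. Choose the trivialization so that the resulting diffeomorphism with $X\times D^{4d+2}$ induces the given stable isomorphism $TM\otimes\mathbb C\cong TX$. It then matches the almost complex structures up to homotopy. Both $X\times\mathbb C^{2d+1}$ and the convexification of $T^*M$ have Weinstein structures with handles of index at most $d$. They are subcritical, hence Weinstein homotopic \cite[Theorem 14.5]{CE}.

The stop of $X_{2d+1}$ is a Weinstein hypersurface. By general position its core misses the Legendrian boundary stop of $T^*M$. After shrinking, the hypersurface therefore lies over the interior of $M$. A perturbation makes its core $\Lambda$ subanalytic \cite[Section 7]{GPS2}. Take $\wM$ to be the double of $M$.
\end{proof}

We next compare stabilization of Lagrangians with stabilization of sheaves. A \emph{unit model} is a model $(N,\Gamma)$ in which $N$ is a $k$-disk and $\Gamma$ is a standard unknot in the boundary of the convexification $\mathbb C^k$. Thus $Y(N,\Gamma)$ is a presentation of $T^*D^k$, and $\C(N,\Gamma)\cong\Mod R$. We require that the generating sheaf $G$ have stalk $R$ at some point $y$ off the front. Then $T^*_yN$ is a generator. The basic example is
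\[\mathbb I:\qquad N=[-1,3]\subset S^1,\qquad G=R_{[0,1]},\qquad\Gamma=\ms^\infty G.\]

\begin{lemma}\label{lem:stab}
For a unit model, $F\mapsto F\boxtimes G$ is an equivalence from $\C(M,\Lambda)$ to the category of the product model. There is a shifted rank one local system $\ell$ on $M$ such that
\[h_{E\times T^*_yN}(F\boxtimes G)\cong h_E(F\otimes\ell)\]
naturally in $E$ and $F$. The same holds for the unstopped sector $T^*N$ over an open disk, with $G$ constant.
\end{lemma}

\begin{proof}
The first claim is (D). Through it, multiplication by $T^*_yN$ becomes a fully faithful endofunctor $\kappa$ of $\C(M,\Lambda)^c$. By compatibility with stop removal we may assume $\Lambda=\Lambda_S$. By (A) and (B), $\kappa$ fixes, up to shift, the corepresentatives of generic stalks and microstalks. These generate, so $\kappa$ is an equivalence. It preserves the vanishing of each of these stalks and microstalks, so it preserves the category of sheaves supported on any subcomplex.

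Among sheaves supported on a closed simplex $\bar\sigma$, the right orthogonal to those supported on $\partial\sigma$ is a copy of $\Mod R$ generated by $R_{\bar\sigma}$. Hence $\kappa(R_{\bar\sigma})$ is a shift of $R_{\bar\sigma}$. Now $\Hom(R_{\bar\tau},R_{\bar\sigma})$ is $R$ in degree zero if $\sigma\le\tau$, and vanishes otherwise. Since $M$ is connected, all the shifts agree. On these morphisms $\kappa$ acts by an $R^\times$-valued $1$-cocycle on $S$. The sheaves $R_{\bar\sigma}$ generate, so $\kappa$ is the tensor product with a shifted rank one local system. The proof for the open disk is identical.
\end{proof}

\begin{lemma}\label{lem:pairs}
The functors $h_{C(K,K')}$ of labelled pairs are exactly the functors
\[F\longmapsto\Gamma(K,K';f^*F),\]
where $(K,K')$ is a compact subanalytic pair and $f:K\to M$ is continuous and subanalytic. The map $f$ is homotopic to the map defined by the labelling.
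\end{lemma}

\begin{proof}
Given $f$, triangulate $(K,K')$ so that each open simplex $\kappa$ maps into an open simplex $g(\kappa)$ of $S$. Continuity makes $g$ order-preserving. Conversely, given $g$, let $f$ be the induced map of barycentric subdivisions. It sends each open simplex $\kappa$ into $g(\kappa)$.

In either case $f^*F$ is constructible, with stalk $F(g(\kappa))$ on $\kappa$. Its relative simplicial cochain complex is $\Hom(C(K,K'),F)$. Any two maps sending each closed simplex $\kappa$ into the closed simplex $g(\kappa)$ are homotopic.
\end{proof}

For a null-homotopic pair, the twist by $\ell$ changes this functor only by a shift. So when discussing such pairs we may identify the categories of all stabilizations by $F\mapsto F\boxtimes G$.

\subsection{Constructing Lagrangian disks}

We first record how to recognize the sheaf of a Lagrangian. The argument is that used for infinitesimally wrapped categories in \cite{GPS2}.

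\begin{lemma}\label{lem:sheaf}
Let $\Sigma\subset S^*\wM$ be a closed analytic Legendrian disjoint from $\Lambda$. Let $L\subset T^*\wM$ be a brane whose boundary is a small negative Reeb pushoff of $\Sigma$. There is a compact object $F_L$ of $\Sh_\Sigma(\wM)$ with $h_L=\Hom(F_L,-)$ and $\End F_L=H^*(L)$. Its stalk at a point $x$ off the front is $HF^*(L',T^*_x\wM)$, where $L'$ is $L$ wrapped sufficiently close to $\Sigma$.
\end{lemma}

\begin{proof}
Let $F_L$ correspond to $L$ under (B) for the stop $\Lambda\sqcup\Sigma$. The Reeb flow from $\partial L$ towards $\Sigma$ is a cofinal wrapping. This gives the endomorphisms and the stalks. Small linking disks of $\Lambda$ miss the entire wrapping, so $F_L$ has no microstalks along $\Lambda$. Removing the stop $\Sigma$ gives the formula for $h_L$.
\end{proof}

In a coordinate chart, consider the \emph{saucer}
\[Z_0=\{(x,t):|x|<1,\ -(1-|x|^2)^{3/2}<t\le(1-|x|^2)^{3/2}\}.\]
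The Legendrian $\Sigma_0=\ms^\infty R_{Z_0}$ is a small standard unknot. Write $\Delta_0$ for its standard filling.

\begin{lemma}\label{lem:unique}
In Lemma \ref{lem:sheaf}, suppose that $L$ is a trivial disk in $T^*\wM$. Let $F'$ be a constructible sheaf with perfect stalks such that $\ms^\infty F'\subset\Sigma$, $\End F'=R$, and $\Hom(F',-)$ vanishes on local systems. Then $F_L$ is a shift of $F'$.
\end{lemma}

\begin{proof}
A trivial disk is zero in $\W(T^*\wM)$, so $\Hom(F_L,-)$ also vanishes on local systems. Every sheaf in $\Sh_{\Sigma_0}(\wM)$ is the sum of a local system and a sheaf $A\otimes R_{Z_0}$ with $A\in\Mod R$. Since $\Sigma$ is isotopic to $\Sigma_0$, (C) identifies the left orthogonal of the local systems in $\Sh_\Sigma(\wM)$ with $\Mod R$. Both $F_L$ and $F'$ become perfect complexes with endomorphisms $R$. Such a complex is a shift of $R$.
\end{proof}

\begin{proposition}\label{prop:construct}
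Let $(K,K')$ be a labelled pair for a model $(M,\Lambda)$, and let $m\ge2\dim K+1$. Identify the categories of the models below by Lemma \ref{lem:stab}.
\begin{enumerate}
\item The functor $h_{C(K,K')}$ is corepresented by an embedded exact brane in the model $(M,\Lambda)\times\mathbb I^m$.
\item If the pair is null-homotopic, this functor is corepresented by a trivial disk in the model $(M,\Lambda)\times\mathbb I^{m+1}$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $f:K\to M$ be as in Lemma \ref{lem:pairs}. Embed $K$ piecewise linearly in $(0,1)^m$, and identify $K$ with the graph of $f$ in $M^+\times(0,1)^m$. Over this open set, $F\boxtimes R_{[0,1]^m}$ is the pullback $H$ of $F$, and the relative core is $c=c_\Lambda\times0$.

Choose nonnegative subanalytic $C^1$ functions with zero sets $K$ and $K'$ \cite{DM}. By the microlocal Bertini--Sard theorem, their small positive level sets are regular, with conormals disjoint from $c$. Non-characteristic deformation \cite[5.4.19, 8.3.12]{KS} then gives arbitrarily small neighborhoods $O\supset K$ and $O'\supset K'$, with $\overline{O'}\subset O$, such that
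\begin{equation}\label{eq:nbhd}
\Gamma(O,O';H)\xrightarrow{\ \sim\ }\Gamma(K,K';f^*F)
\end{equation}
for every $F$. A $C^1$-small perturbation makes their boundaries analytic and preserves these properties.

(1) Put $\Sigma=\ms^\infty R_{O\setminus O'}$. Let $L$ be the standard Lagrangian of this region \cite{NZ,GPS2}: smooth the corner of $\ms R_{O\setminus O'}$, and push its boundary slightly backwards. It is embedded, exact, diffeomorphic to $\overline O\setminus O'$, and graphical over the interior. We treat each component separately, work over $\Z$, and extend scalars at the end.

By Lemma \ref{lem:sheaf}, $F_L$ has rank one inside the region and vanishes outside its closure. Its microsupport prescribes its extension across the boundary. So, after choosing the grading, $F_L$ is a rank one local system on $O\setminus O'$, extended by zero.

The orientation data on $L$ form a torsor over $H^1(L;\Z/2)$. Distinct choices give non-isomorphic sheaves, since the morphisms between them are the cohomology of $L$ with a nontrivial sign local system, which has no $H^0$. The rank one local systems on the region are indexed by the same finite group. Hence some choice gives $F_L=\Z_{O\setminus O'}$. Now \eqref{eq:nbhd} proves (1).

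(2) Since $f$ is null-homotopic, it extends over a closed ball in $(0,1)^m$ containing $K$ in its interior. Approximate the extension by a smooth map. A tubular neighborhood of its graph, with corners rounded, is a smooth closed ball $B\subset M^+\times(0,1)^m$ of codimension zero. For a sufficiently good approximation, the interior of $B$ contains $K$, and we take $\overline O$ inside it.

Choose functions $a,b:B\to(0,2)$, smooth and satisfying $a<b$ in the interior, such that:
\begin{itemize}
\item near $\partial B$, their graphs form the edge of a saucer at height $3/2$;
\item $\{a<1\}=O$ and $\{b<1\}=O'$, and $1$ is a regular value of both.
\end{itemize}
Let
\[Z=\{(x,t):x\in\operatorname{int}B,\ a(x)<t\le b(x)\}.\]
Interpolate $a$ and $b$ linearly to the standard sheets, then shrink $B$. This shows that $Z=\psi(Z_0)$ for a diffeomorphism $\psi$ isotopic to the identity. The cotangent lift of $\psi$ carries $\Delta_0$ to a trivial disk $D$ with boundary $\ms^\infty R_Z$.

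Every covector in $\partial D$ has nonzero $dt$-component. So $\partial D$ could meet the stop only at $t=1$, at a point where a conormal to $\partial O$ or $\partial O'$ lies in $c$. There are no such points.

By a small contact isotopy supported away from the stop, move $\partial D$ to an analytic Legendrian $\Sigma$ \cite[Chapter 6]{CE}. By (C), the transform of $R_Z$ corepresents the same functor on our category as $R_Z$. It satisfies the hypotheses of Lemma \ref{lem:unique}. Thus $h_D=\Hom(R_Z,-)$ for a suitable grading of $D$.

Finally, $Z=U_a\setminus U_b$, where $U_a=\{a(x)<t<2\}$ and $U_b=\{b(x)<t<2\}$ are open sets over $\operatorname{int}B$. The intersection $U_a\cap\{t\le1\}$ is a bundle of intervals over $O$, and likewise for $U_b$ and $O'$. Therefore
\[\Hom(R_Z,H\boxtimes R_{[0,1]})=\Gamma(U_a,U_b;H\boxtimes R_{[0,1]})\cong\Gamma(O,O';H).\]
Together with \eqref{eq:nbhd}, this proves (2).
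\end{proof}

With Lemma \ref{lem:present}, this proves (3)$\Rightarrow$(2) in Theorem \ref{thm:disks} for
\[k=(2d+1)+(m+1)\ge2d+2\dim K+3.\]

\subsection{Constructing subdomains}

\begin{lemma}\label{lem:carve}
A trivial disk $D$ in a Weinstein pair of dimension $2n$ is the cocore of an $n$-handle whose complement is a Weinstein subdomain.
\end{lemma}

\begin{proof}
Extend the isotopy from $D$ to the small standard disk to an ambient isotopy, and apply it also to the stop. We may thus assume that $D$ is the small standard disk. This is the cocore of the $n$-handle in a cancelling pair of handles of indices $n-1$ and $n$, attached in a Darboux ball; compare \cite[Section 2.2]{LS}. The core of the stop misses $\partial D$. Shrink the stop until it misses a neighborhood of $\partial D$, make the $n$-handle thin, and remove it.
\end{proof}

\subsection{Bounding the number of stabilizations}

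In this subsection complexes are indexed homologically. Let $(M,\Lambda)$ be a model, and let $M'$ be either $M$ or its universal cover. We also write $F$ for the pullback of $F\in\C(M,\Lambda)$ to $M'$.

\begin{lemma}\label{lem:fold}
Let $E$ be a bounded complex of finitely generated free modules over the face poset of $M'$. There are a two-dimensional unit model $(N,\Gamma)$, with generator $G$, and a compactly supported constructible complex $E'$ on $M'\times N$ such that
\[\Hom(E',F\boxtimes G)\cong\Hom(E,F)\]
naturally in $F$, and the cohomology sheaves of $E'$ lie in two consecutive degrees.
\end{lemma}

\begin{proof}
After shifting, write $E=(E_l\to\dots\to E_0)$. Let $Z_j\subset E_j$ be the cycles, and let $A_j$ be the subcomplex $E_{j+1}\to Z_j$ in degrees $j+1$ and $j$. Mapping $Z_j[j]$ to $A_j$ and $A_{j-1}$ by the inclusions, with opposite signs, gives an exact sequence
\begin{equation}\label{eq:zigzag}
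0\to\bigoplus_{j=1}^lZ_j[j]\to\bigoplus_{j=0}^lA_j\to E\to0.
\end{equation}

Start with the saucer front in the plane, and call its interior $\Omega_0$. Perform $l$ successive Reidemeister I moves, each creating a triangle above the current top strand. Let $\Gamma$ be an analytic representative of the result. Its front bounds a stack of open regions $\Omega_0,\dots,\Omega_l$, with consecutive regions meeting at a crossing.

Let $G$ be the transform of the saucer sheaf. By the local description at a crossing \cite{STZ}, $G$ is $R[i]$ on $\Omega_i$ and zero on the exterior. Near the crossing above $\Omega_i$, it is the nonsplit extension of $R[i]$ on the closed lower quadrant by $R[i+1]$ on the open upper quadrant.

Let $O$ be a small disk around this crossing, in coordinates where the strands are the diagonals. Let $O^+$ be its open upper half. Consider the zigzag
\[R_{\Omega_i}\leftarrow R_{O\cap\Omega_i}\to R_O\leftarrow R_{O^+}\to R_{\Omega_{i+1}}[1].\]
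The first three arrows come from inclusions. For the last, cover $O^+$ by the complements of the closed left quadrant and the closed right quadrant. These meet in $O\cap\Omega_{i+1}$. Take the Mayer--Vietoris boundary map and compose with the inclusion into $\Omega_{i+1}$.

Every arrow induces an isomorphism on $\Hom(-,G)$. For the first two this follows from the local description. For the third, vertical covectors at the crossing do not lie in $\ms G$. For the last, $G$ has no cohomology on either member of the cover.

Put $Q_i=R_{\Omega_i}[i]$, and let $Q_i'$ be the homotopy fiber product of $R_{O\cap\Omega_i}[i]$ and $R_{O^+}[i]$ over $R_O[i]$. Since $O\cap\Omega_i$ and $O^+$ are disjoint, $Q_i'$ is a sheaf with free stalks placed in degree $i-1$. We have maps $Q_i\leftarrow Q_i'\to Q_{i+1}$ that become isomorphisms under $\Hom(-,G)$. Along this chain, identify all the resulting complexes compatibly with $R$.

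Combine these maps with those in \eqref{eq:zigzag}, and set
\[E'=\operatorname{cone}\Big(\bigoplus_{j=1}^lZ_j[j]\boxtimes Q'_{l-j}\longrightarrow\bigoplus_{j=0}^lA_j\boxtimes Q_{l-j}\Big).\]
The source lies in degree $l-1$ and the target in degrees $l$ and $l+1$. So $E'$ has cohomology only in degrees $l$ and $l+1$. For compactly supported constructible $A$ and $Q$, we have
\[\Hom(A\boxtimes Q,F\boxtimes G)=\Hom(A,F)\otimes\Hom(Q,G).\]
The required isomorphism now follows from \eqref{eq:zigzag}.
\end{proof}

\begin{lemma}\label{lem:realize}
Let $T$ be a locally finite simplicial complex of dimension at most $w$. Let $R\subset\Q$ satisfy $\pi_i^s\otimes R=0$ for $0<i\le w$. Every complex $C$ of finitely generated free $R[T]$-modules in degrees $w+2,\dots,2w+2$ is quasi-isomorphic to $C(K,K')$ for a pair labelled by $T$ with $\dim K\le2w+2$.
\end{lemma}

\begin{proof}
Let $K'$ be a finite subcomplex of $T$ containing the labels of the generators of $C$, with each simplex labelled by itself. For a labelled complex $K$, write $K(\sigma)$ for the subcomplex with labels at most $\sigma$. Then
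\[\Hom(P_\sigma,C(K,K'))=C_*(K(\sigma),K'(\sigma);R).\]
For each label $\sigma$ of a generator, $K'(\sigma)$ is a closed simplex.

We attach one cell for each generator of $C$, in order of degree. Suppose that $K$ realizes the part of $C$ in degrees at most $j$, where $j\le2w+1$. The boundary of a generator of degree $j+1$ with label $\sigma$ is a class $z\in H_j(K(\sigma);R)$. The space $K(\sigma)$ is $(w+1)$-connected, so its $j$th homotopy group is stable by the Freudenthal theorem. The Atiyah--Hirzebruch spectral sequence and the hypothesis on $R$ show that the Hurewicz map is onto after tensoring with $R$.

Thus a unit multiple of $z$ is represented by a simplicial map from a triangulated sphere to $K(\sigma)$. Attach its simplicial mapping cone, and label all new simplices by $\sigma$. The labelling remains order-preserving. After rescaling the generator by that unit, the new cell has the required boundary.
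\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:uniform}]
Use the model of Lemma \ref{lem:present}. Take $M'=M$ for (1) and $M'=\widetilde M$ for (2), and apply Lemma \ref{lem:fold} to a complex $E$ on $M'$. The product $M\times N$ has dimension $e=3d+3$. Triangulate it so that $E'$ is constructible for the lifted triangulation $T$ of $M'\times N$.

Chains in the face poset of $T$ have length at most $e$, and $R$ has global dimension at most one. So each constructible sheaf with compact support has a free resolution of length at most $e+1$. Hence a shift of $E'$ is represented in degrees $w+2,\dots,2w+2$, where $w=e+2=3d+5$.

The first $p$-torsion in the stable stems has degree $2p-3$. Every prime with $2p-3\le w$ is at most $2d+4$, so Lemma \ref{lem:realize} applies. Projecting the labels to $M\times N$ gives a labelled pair of dimension at most $6d+12$. In case (2) this pair is null-homotopic, since it lifts to the contractible space $\widetilde M\times N$.

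Proposition \ref{prop:construct} now gives a brane, and in case (2) a trivial disk, whenever
\[k\ge(2d+1)+2+\big(2(6d+12)+2\big)=14d+29.\]
The twist in Lemma \ref{lem:stab} permutes the objects of $\Tw\W(X;R)$, and fixes up to shift those coming from $\widetilde S$. This proves (1), and shows that every object coming from $\widetilde S$ is a trivial disk in $X_k$.

Conversely, a null-homotopic pair lifts to $\widetilde S$. So Theorems \ref{thm:disks} and \ref{thm:main}, with Lemma \ref{lem:carve}, give the rest of (2). For the final assertion, note that $E\oplus E[1]$ lies in $\Tw\W$ for every $E$ in $\Perf\W$ \cite{Tho}.
\end{proof}

\section{Classifying Lagrangian disks}\label{sec:classify}

\subsection{Trivial disks and broken geodesics}

Let $U$ be a linking disk of the stop in $\mathbb I$. It is a generator, so multiplication by $U$ agrees with stabilization up to shift.

\begin{lemma}\label{lem:trivial}
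If $D\subset T^*\wM$ is a Lagrangian disk of dimension $n\ge2$, then the cylindrized product $D\times U$ is a trivial disk in $T^*(\wM\times S^1)$.
\end{lemma}

\begin{proof}
Apply the Legendrian neighborhood theorem to $\partial D$, and extend over the compact part of $D$ by the Lagrangian neighborhood theorem. This identifies a neighborhood of $D$ with $T^*B^n$, for a small ball $B^n$. The identification takes $D$ to the central fiber and respects Liouville forms near infinity.

The two forms differ by an exact form. Since $\partial D$ is connected, its primitive can be chosen to vanish near infinity. Cut off this primitive in the base directions and shrink $B^n$. We obtain a compactly supported deformation of the Liouville form on $T^*\wM$, after which $T^*B^n$ is a Liouville subsector with $D$ as a fiber.

By (A), the product of this fiber with $U$ is isotopic, inside the product subsector, to a small linking disk. So it is trivial. Undoing the deformation changes the cylindrized product only by an isotopy.
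\end{proof}

\begin{proposition}\label{prop:broken}
Let $D\subset T^*\wM$ be a trivial disk whose boundary misses $\Lambda$. Up to shift, $D$ corepresents the functor $\Gamma(K,K';f^*(-))$ on $\Sh_\Lambda(\wM)$, for a compact subanalytic pair and a null-homotopic subanalytic map $f:K\to\wM$.
\end{proposition}

\begin{proof}
Choose an analytic metric, let $\gamma_t$ be its geodesic flow, and fix $\epsilon$ less than half the injectivity radius. By \cite[Example 3.11]{GKS}, the constant sheaves on the closed and open $\epsilon$-neighborhoods of the diagonal in $\wM\times\wM$ are invertible kernels. They move microsupports by $\gamma_\epsilon$ and $\gamma_{-\epsilon}$, in some order.

Let $\chi$ be a contactomorphism $C^\infty$-close to $\gamma_{\pm\epsilon}$. Its graph is the conormal of a hypersurface close to $\{\operatorname{dist}=\epsilon\}$, and every nearby hypersurface arises in this way. Let $\Omega$ be the corresponding closed or open neighborhood of the diagonal. Apply the uniqueness in (C) to an isotopy between the two hypersurfaces. It shows that $R_\Omega$ is the composite of the original kernel and the quantization of a contact isotopy. Hence $R_\Omega$ is invertible and moves microsupports by $\chi$.

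Since $D$ is trivial, $\partial D=\phi(\Sigma_0)$ for the endpoint $\phi$ of a contact isotopy. Write $\phi=\phi_l\cdots\phi_1$ with each $\phi_i$ close to the identity, and factor
\[\phi_i=\gamma_{-\epsilon}\circ(\gamma_\epsilon\phi_i).\]
We obtain domains $\Omega_1,\dots,\Omega_{2l}$. Perturb their boundaries to be analytic. The composite contactomorphism now carries $\Sigma_0$ to an analytic Legendrian $\Sigma$ close to $\partial D$. Isotope $D$, away from $\Lambda$, until its boundary is a small negative pushoff of $\Sigma$.

The composite $R_{\Omega_{2l}}\circ\dots\circ R_{\Omega_1}\circ R_{Z_0}$ equals $\pi_!R_W$, where
\[W=\{(x_0,\dots,x_{2l}):x_0\in Z_0,\ (x_i,x_{i-1})\in\Omega_i\}\]
and $\pi$ is the last projection. The set $W$ is locally closed and subanalytic. The kernels are equivalences that preserve local systems, so $\pi_!R_W$ satisfies the hypotheses of Lemma \ref{lem:unique}. Thus $D$ corepresents a shift of $\Hom(\pi_!R_W,-)$.

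Let $V$ be the set of sequences with $x_0$ in a fixed open coordinate ball containing $\overline{Z_0}$, and with $\operatorname{dist}(x_i,x_{i-1})<2\epsilon$ for all $i$. It is an iterated disk bundle over a ball, hence contractible, and it contains $\overline W$. On $V$, the functor $\pi^!$ is therefore a shift of $\pi^*$. Put
\[O_1=V\setminus(\overline W\setminus W),\qquad O_2=V\setminus\overline W.\]
These sets are open and $W=O_1\setminus O_2$. So, up to shift,
\[\Hom(\pi_!R_W,F)=\Hom(R_W,\pi^!F)\cong\Gamma(O_1,O_2;\pi^*F).\]

Triangulate $\wM^{2l+1}$ compatibly with $O_1$, $O_2$, and the preimage of a stratification adapted to $\Lambda$. Let $K$ and $K'$ be the unions of the closed simplices of the barycentric subdivision contained in $O_1$ and $O_2$. A constructible sheaf has the same cohomology on $(O_1,O_2)$ as on $(K,K')$. The map $f=\pi|_K$ factors through $V$, so it is null-homotopic.
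\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:disks}]
We proved (3)$\Rightarrow$(2) above, and (2)$\Rightarrow$(1) is immediate. Suppose that $E$ is a disk $D$ in some stabilization. Stabilizing further, we may assume that $D$ lies in a model $(M,\Lambda)\times\mathbb I^{j-1}$ and has dimension at least two. By general position $\partial D$ misses the boundary stop, so we may place $D$ in the corresponding cotangent sector.

By Lemma \ref{lem:trivial} and Proposition \ref{prop:broken}, $D\times U$ corepresents a shift of $\Gamma(K,K';f^*(-))$ for a null-homotopic map
\[f:K\to\wM\times(S^1)^j.\]
We evaluate this functor on the sheaves $F\boxtimes R_{[0,1]^j}$ with $F\in\C(M,\Lambda)$. It is unchanged if we intersect the pair with $f^{-1}(M\times[0,1]^j)$. After doing so, project to $M$. The resulting map is null-homotopic in $\wM$, and hence in its retract $M$. Lemmas \ref{lem:stab} and \ref{lem:pairs} now give (3).
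\end{proof}

Both directions of this proof apply to any model, not only the one in Lemma \ref{lem:present}.

\subsection{Disks in cotangent bundles and products}

\begin{proof}[Proof of Theorem \ref{thm:product}]
Let $(M,\Lambda)$ be a model for a stabilization of $X$. Then $(M,\Lambda)\times(N,\varnothing)$ is a model for a stabilization of $X\times T^*N$. By Theorem \ref{thm:disks} and Lemma \ref{lem:pairs}, each cocore outside $V$ is given by a null-homotopic map $K\to M\times N$.

Sheaves in the product model are locally constant along $N$. So we may homotope the second component of this map to a constant $q$ without changing the functor. The functor is then restriction to $M\times\{q\}$, followed by the functor of a null-homotopic pair over $M$. By (B) and the last sentence of Lemma \ref{lem:stab}, the cocore is a shift of $C(K,K')\times T^*_qN$. Taking the disjoint union over the cocores gives $E$. The formula for $\Perf\W(V)$ follows from (D), since $T^*_qN$ generates $\Perf\W(T^*N)=\Perf C_*(\Omega N)$.

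Conversely, let $n=\dim N$. Under either dimension hypothesis, $E$ is a trivial disk in $X_n$, by Theorem \ref{thm:disks} or the proof of Theorem \ref{thm:uniform}. The domain $X\times T^*N$ is obtained by gluing the Weinstein pairs $X_n$ and $X\times T^*(N\setminus\operatorname{int}D^n)$ along their common stop \cite{El}. The handle provided by Lemma \ref{lem:carve} is attached away from that stop, so it can be attached after the gluing. Omitting it gives the required subdomain.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:cotangent}]
Use the model $(N,\varnothing)$, whose sheaves are the local systems. If $f:K\to N$ is null-homotopic, then $\Gamma(K,K';f^*F)\cong C^*(K,K';\Z)\otimes F_q$ naturally in $F$. By Theorem \ref{thm:disks}, every disk is therefore of the form $C\otimes T^*_qN$.

We conclude as in \cite{LS}. The complex $C$ is a sum of shifts of $\Z$ and of complexes $\Z\xrightarrow{m}\Z$ with $m\ne0$. A summand of the first kind makes the kernel the whole category. A summand of the second kind generates the same thick subcategory as the cones of the primes dividing $m$. Since the fiber generates, the quotient inverts exactly those primes. Existence for $\dim N\ge5$ is \cite[Theorem 1.1]{LS}.
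\end{proof}

\subsection{An obstruction from Steenrod operations}

Let $B_0\subset\mathbb R^n$ be a closed connected submanifold of codimension at least two. Let $B$ be a closed tubular neighborhood with analytic boundary, $M$ a larger ball, and $\Lambda=\ms^\infty R_B$. Then $X=Y(M,\Lambda)$ is $\mathbb C^n$ with a smooth Legendrian stop, so it is contractible. The category $\C(M,\Lambda)$ consists of the local systems on $B$.

Thus $X$ has the same wrapped category as $T^*B_0$, but its subdomains are very different. Over $\Q$, only the zero subcategory and the whole category are geometric for $T^*B_0$, by the proof of Corollary \ref{cor:cotangent}. For $X$, every finitely generated thick subcategory is geometric, by Theorem \ref{thm:uniform}. Over $\Z$ an obstruction remains, in the spirit of Serre's work on Steenrod-invariant ideals \cite{Ser}.

\begin{proof}[Proof of Theorem \ref{thm:steenrod}]
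Take $B_0=SU(3)\subset\mathbb R^{18}$. The compact objects of $\C(M,\Lambda)$ are the perfect modules over $A=C_*(\Omega SU(3);\Z)$. By \cite{Bott},
\[H_*(A)=\Z[x,y],\qquad|x|=2,\quad|y|=4,\]
where $x$ and $y$ come from the cells of a map $\mathbb{CP}^2\to\Omega SU(3)$. Let $\mathrm{Sq}$ denote the total dual Steenrod operation on mod $2$ homology. The structure of $\mathbb{CP}^2$ gives $\mathrm{Sq}\,x=x$ and $\mathrm{Sq}\,y=y+x$.

Let $E$ be the cone of $y:A[4]\to A$. Its mod $2$ homology is $\mathbb F_2[x]$. For every object of the thick subcategory generated by $E$, the mod $2$ homology is finitely generated over $\mathbb F_2[x,y]$ and is killed by a power of $y$.

Suppose that this subcategory is geometric. By Theorem \ref{thm:main}, applied to this model, it is generated by some $C(K,K')$. This module is the relative chain complex of a pair of spaces with an action of $\Omega SU(3)$. Indeed, restrict $(K,K')$ to the preimage of $B$, and pull back the path fibration of $B\simeq SU(3)$.

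Let $H$ be its mod $2$ homology. The Cartan formula gives $\mathrm{Sq}(am)=\mathrm{Sq}(a)\mathrm{Sq}(m)$ for $a\in\mathbb F_2[x,y]$ and $m\in H$. The operator $\mathrm{Sq}$ is bijective on $H$, since it is the identity plus terms that lower degree. Hence $y^rH=0$ implies $(y+x)^rH=0$. So $x$ also acts nilpotently, and $H$ is finite-dimensional.

Finite-dimensionality of mod $2$ homology passes to cones and summands. It would therefore hold for $E$, which is a contradiction.
\end{proof}

\end{document}
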